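# Zero-temperature droplets move by curvature in every planar finite-range ferromagnet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a translation-invariant, finite-range, genuinely two-dimensional ferromagnet on $\mathbb Z^2$ at phase coexistence. Multi-spin interactions are allowed and no symmetry is assumed. We run the zero-temperature heat bath dynamics from a droplet of "$-$" spins of size $L$ and arbitrary shape. We prove that, in the diffusive limit, the droplet follows an anisotropic curve-shortening flow in the level-set sense, with a coefficient given by a Green–Kubo formula. This establishes the Lifshitz–Spohn prediction at zero temperature for the whole class. It was previously known for the nearest-neighbor model. We also obtain the asymptotic lifetime of a droplet, with explicit constants for the triangular lattice and for next-nearest-neighbor couplings.

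In general the interface is a non-gradient system with hard constraints. The main ingredients are a decomposition of closed forms for such systems, and a multiscale estimate at the directions where the interface dynamics is irreversible.

## 1. Introduction

Suppose that two phases of a spin system coexist and that the dynamics has no conservation law. A droplet of one phase surrounded by the other is then unstable. Lifshitz [Li] argued that its boundary moves with a velocity proportional to the curvature, so that a droplet of size $L$ lives for a time of order $L^2$. Spohn [Sp] made this precise for stochastic Ising models: after diffusive rescaling the motion should be deterministic, with a direction-dependent coefficient equal to a stiffness times a Green–Kubo mobility. The prediction is not tied to any particular Hamiltonian.

It has been confirmed for effective interface models [FS], and for spin systems in which the range of interaction or the rate of an added stirring diverges [DOPT, KS, Fu]. For a fixed spin-flip dynamics much less is known. At positive subcritical temperatures, a polynomial bound on the mixing time of the planar Ising model with "$+$" boundary conditions was obtained only recently [GG]. At zero temperature, there are bounds on the lifetime with the predicted exponent for nearest-neighbor interactions [CSS, CMST, La].

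To our knowledge, the only model of this kind whose scaling limit has been established is the zero-temperature nearest-neighbor model on $\mathbb Z^2$. This is due to Lacoin, Simenhaus and Toninelli, first for convex droplets [LST1] and then for smooth Jordan domains [LST2]. For other planar ferromagnets there are non-rigorous computations. In particular, Krapivsky and Olejarz [KO] predicted that the limit changes with the range of the interaction.

In the present work we prove convergence, at zero temperature, for all finite-range ferromagnets in the plane. Leaving the nearest-neighbor model raises two difficulties.

First, a monotone piece of the nearest-neighbor interface is a symmetric simple exclusion process, whose mean height solves the discrete heat equation exactly. In general there is no such identity. The interface is a non-gradient lattice gas, and its hard constraints put it outside the usual setting of Varadhan's method [Va, KLO, VY, BaS]. We prove the required decomposition of closed forms directly. The tool is a finite word that can be inserted anywhere in the interface and moved through it, much like the mobile clusters of kinetically constrained lattice gases [BT].

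Second, at finitely many directions the motion proceeds by the irreversible removal of whole rows. Entropy estimates lose a logarithm there. We control these directions with reversible barriers, one for each dyadic depth below the outermost row.

The two estimates are assembled by monotonicity. We compare the droplet with simpler evolutions inside small boxes, as in [LST2], and conclude by the viscosity method of Barles and Souganidis [BS].

## 2. Model and results

### 2.1. The dynamics

We identify a configuration with its set $A\subset\mathbb Z^2$ of "$-$" spins. The formal Hamiltonian is
$$H(A)=\sum_{z\in\mathbb Z^2}W\big((A-z)\cap \mathsf B\big),$$
where $\mathsf B\subset \mathbb Z^2$ is finite and $W$ is a real function on the subsets of $\mathsf B$. We assume:

- **(H1)** *Ferromagnetism:* $W(X\cup Y)+W(X\cap Y)\le W(X)+W(Y)$.
- **(H2)** *Coexistence:* $W(\emptyset)=W(\mathsf B)=0$.
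- **(H3)** *Two-dimensionality:* the surface tension $\tau(n)=\int_{\mathbb R}W(\{b\in\mathsf B:n\cdot b<s\})\,ds$ satisfies $\tau(n)+\tau(-n)>0$ for all $n\neq0$.

The basic example is a *pair ferromagnet*, $W(X)=\sum_{v\in\mathcal N}J_v|\mathbf 1_X(0)-\mathbf 1_X(v)|$. Here $\mathcal N\subset\mathbb Z^2\setminus\{0\}$ is finite, symmetric and spans $\mathbb R^2$, and $J_v=J_{-v}>0$. A multi-spin example is $W(X)=f(|X|)$, where $\mathsf B$ is not contained in a line and $f\not\equiv0$ is concave and vanishes at $0$ and $|\mathsf B|$.

Each spin is updated at rate one. It takes the value of lower energy, and a fair coin decides ties. Given a compact set $\mathcal D\subset\mathbb R^2$, we start from $A(0)=L\mathcal D\cap\mathbb Z^2$ and study the rescaled droplet
$$\mathcal A_L(t)=L^{-1}A(L^2t).$$
We say that it *contains* a subset of $\mathbb R^2$ if it contains all points of $L^{-1}\mathbb Z^2$ in that subset. "W.h.p." means with probability tending to one.

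### 2.2. The anisotropy function

For $V\subset\mathbb Z^2$, call $A$ a *$V$-ideal* if $A-v\subset A$ for all $v\in V$.

**Lemma 2.1.** *There are finitely many unit vectors, called singular, that cut the circle into open arcs of length less than $\pi$ with the following property. Each arc has the form $\{n: n\cdot v>0\ \forall v\in V\}$ for a finite set $V\subset\mathbb Z^2$. From a $V$-ideal, every flip that produces a $V$-ideal occurs at rate $1/2$, and no other flip occurs.*

The other directions are called *regular*. Fix an arc, and let $\Gamma$ be the lattice generated by $V$. On $V$-ideals, the cosets of $\Gamma$ evolve independently and in the same way.

Choose a basis $(e_1,e_2)$ of $\Gamma$ such that $e_2$ is a sum of elements of $V$ and is interior to the cone spanned by $V$. Nontrivial ideals of $\Gamma$ are then subgraphs $\{xe_1+ye_2:y\le h(x)\}$. The functions $h:\mathbb Z\to\mathbb Z$ that arise are called *admissible*. The relation $n\cdot(e_1+\rho e_2)=0$ identifies the arc with an interval of slopes $(\rho_-,\rho_+)$. For each $\rho$ in this interval, the increments $\eta_x=h(x)-h(x-1)$ have a stationary Markov law $\pi_\rho$ of maximal entropy with mean $\rho$. Section 3 gives the details.

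Let $\theta_x$ denote the shifts, and let $\Omega^\uparrow$ be the event that $h+\delta_0$ is admissible. Put $\nabla_xF(h)=F(h+\delta_x)-F(h)$ if $h+\delta_x$ is admissible, and $\nabla_xF(h)=0$ otherwise. For a local function $f$ of $\eta$, put $df=\sum_x\nabla_0\theta_xf$. Define
$$\mu(\rho)=\inf_{f\text{ local}}\pi_\rho\big(\mathbf 1_{\Omega^\uparrow}(1-df)^2\big),\qquad \chi(\rho)=\sum_x\mathrm{Cov}_{\pi_\rho}(\eta_0,\eta_x),$$
$$D(\rho)=\frac{\mu(\rho)}{2\chi(\rho)},\qquad a(n)=|e_1+\rho e_2|^2D(\rho).\tag{2.1}$$

The limit flow has inward velocity equal to $a(n)$ times the curvature, where $n$ is the outer normal. For a graph $y=\psi(x,t)$ in the basis $(e_1,e_2)$, this is the equation $\psi_t=D(\psi_x)\psi_{xx}$.

### 2.3. Results

We write the flow in level-set form:
$$\partial_tu=a\big(-\nabla u/|\nabla u|\big)\;\mathbf t\cdot \nabla^2u\,\mathbf t,\qquad u(z,0)=\max\{d(z,\mathcal D^c)-d(z,\mathcal D),-1\},\tag{2.2}$$
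where $\mathbf t$ is a unit vector orthogonal to $\nabla u$.

Solutions are understood in the following viscosity sense. Let $M=\sup a$. When $-p/|p|$ is regular, let $F^+(p,X)=F^-(p,X)=a(-p/|p|)\,\mathbf t\cdot X\mathbf t$. Otherwise, and in particular for $p=0$, let $F^+$ and $F^-$ be the maximum and minimum of $m\,\mathbf t\cdot X\mathbf t$ over $m\in[0,M]$ and unit vectors $\mathbf t\perp p$. Subsolutions satisfy $\partial_tu\le F^+$, and supersolutions satisfy $\partial_tu\ge F^-$.

**Theorem 2.2.** *The function $a$ is bounded, and it is positive and continuous at every regular direction. Problem (2.2) has a unique continuous viscosity solution that equals $-1$ outside a compact set on bounded time intervals.*

The main result is the following.

**Theorem 2.3.** *Assume (H1)–(H3), and let $\mathcal D$ be any nonempty compact set. For all $T,\varepsilon>0$, w.h.p. as $L\to\infty$,*
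$$\{u(\cdot,t)\ge\varepsilon\}\cap L^{-1}\mathbb Z^2\subset\mathcal A_L(t)\subset\{u(\cdot,t)>-\varepsilon\}\qquad\text{for all }t\le T.$$

**Corollary 2.4 (Lifshitz law).** *Let $\mathcal D$ be bounded by a Jordan curve of zero area. Suppose that $\mathcal D$ is convex, or that $W(X)=W(\mathsf B\setminus X)$ for all $X$. Put $\bar a=\int_{S^1}a$. Then, in probability, $L^{-2}|A(L^2t)|\to(|\mathcal D|-\bar at)_+$, and the lifetime of the droplet divided by $L^2$ tends to $|\mathcal D|/\bar a$.*

**Corollary 2.5.** *Consider a pair ferromagnet such that $\mathcal N\cup\{0\}$ is the set of lattice points of a convex set. Let $\mathcal P$ be the polygon whose vertices are the $N$ primitive vectors of $\mathcal N$, in angular order. Then $a(n)$ is half the squared radius of $\mathcal P$ in the direction orthogonal to $n$, and $\bar a=N/2$.*

For $N=4$ this is the flow of [LST1, LST2]. On the triangular lattice $N=6$, so a droplet of $k$ spins lives for a time asymptotic to $k/3$. With nearest and next-nearest neighbors $N=8$ and $a(n)=1/(2\|n\|_\infty^2)$. Up to the unit of time, this is the equation predicted in [KO].

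The variational formula is needed already for $\mathcal N=\pm\{(1,0),(1,1),(1,-1)\}$. For $n$ near $(1,0)$, that interface is the generalized exclusion process with at most two particles per site, the non-gradient system of [KLO].

### 2.4. Generalizations and open problems

1. *Other rates.* The proof of Theorem 2.3 uses only Lemma 2.1, finite range and monotonicity. The rates of energy-lowering flips may therefore be changed, as long as these properties are kept. For a pair ferromagnet the limit depends on $\mathcal N$ but not on the values $J_v$.

2. *Fattening.* If the zero set of $u$ develops an interior, Theorem 2.3 says nothing about the spins there. This does not happen in the setting of Corollary 2.4.

3. *Regularity.* We do not know whether $a$ always extends continuously to the singular directions, as it does in Corollary 2.5.

Below, $c$ and $C$ denote positive constants that may change from line to line. Integer parts are omitted when they play no role.

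## 3. Interfaces at equilibrium

### 3.1. Proof of Lemma 2.1

Take $n$ such that $b\mapsto n\cdot b$ is injective on $\mathsf B$. List $\mathsf B$ in increasing order as $b_1,b_2,\dots$, and put $\mathsf B_i=\{b_1,\dots,b_i\}$. Following Edmonds' greedy construction [Ed], set
$$\gamma(b_i)=W(\mathsf B_i)-W(\mathsf B_{i-1}),\qquad \widetilde W(X)=W(X)-\sum_{b\in X}\gamma(b).$$
By (H2), $\sum_b\gamma(b)=0$, so $W$ and $\widetilde W$ give the same energy differences. By (H1), $\gamma(b_i)\le W(X\cap \mathsf B_i)-W(X\cap \mathsf B_{i-1})$ for $b_i\in X$. Summing over $b_i\in X$ gives $\widetilde W\ge0$.

By (H1) again, the zeros of $\widetilde W$ are closed under union and intersection. They include every $\mathsf B_i$. Hence they are the down-sets of a partial order $\prec$ on $\mathsf B$ compatible with $n$. Let $V=\{b'-b:b\prec b'\}$.

A set $A$ is a $V$-ideal if and only if all the terms $\widetilde W((A-z)\cap\mathsf B)$ vanish. So a flip from a $V$-ideal costs no energy if it produces a $V$-ideal, and positive energy otherwise.

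If some $n'\ne0$ were orthogonal to $V$, the sets $\{\pm n'\cdot b<s\}$ would all be zeros of $\widetilde W$. This would give $\tau(n')+\tau(-n')=0$, against (H3). Thus $\{n':n'\cdot v>0\ \forall v\in V\}$ is an arc of length less than $\pi$ containing $n$.

For a generic $n'$ in this arc, the initial segments of $\mathsf B$ are zeros of $\widetilde W$. So $n'$ yields the same $\gamma$ and the same $V$. Two of our finitely many arcs are therefore equal or disjoint, and they cover all but finitely many directions. ∎

### 3.2. Height functions

Fix an arc. Let $\mathbb S$ be the semigroup generated by $V\cup\{0\}$, and $\mathbb K$ the cone spanned by $V$. Every point of $\mathbb K\cap\Gamma$ is a point of $\mathbb S$ plus one of finitely many points of $\Gamma=\mathbb S-\mathbb S$. Hence $\mathbb S$ contains a translate of $\mathbb K\cap\Gamma$. In particular, it contains a primitive vector $e_2$ interior to $\mathbb K$, as required in Section 2.2.

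In the basis $(e_1,e_2)$ we have $\mathbb K=\{y\ge\max(\rho_-x,\rho_+x)\}$. The function $\mathsf c(j)=\min\{y:(j,y)\in\mathbb S\}$ is subadditive, $\mathsf c(0)=0$, and for some $K_0$,
$$\max(\rho_-j,\rho_+j)\le \mathsf c(j)\le\max(\rho_-j,\rho_+j)+K_0.\tag{3.1}$$
A function $h$ is admissible if and only if $h(x+j)-h(x)\le \mathsf c(j)$ for all $x,j$. Since $V$ is finite, it suffices to check this for $|j|\le R$, for a fixed $R$. We record three consequences.

**(a)** Minima, maxima and translates of admissible functions are admissible. So is $\lfloor f\rfloor$, whenever $f$ is Lipschitz with slopes in $[\rho_-,\rho_+]$.

**(b)** Two admissible functions that agree outside a finite interval are connected by flips in that interval. Indeed, from either one we reach their minimum by removing maximal elements one at a time.

**(c)** *Gluing.* Let $h,h'$ be admissible, let $x<x'$, and suppose that
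$$\rho_-(x'-x)+2K_0\le h'(x')-h(x)\le\rho_+(x'-x)-2K_0.$$
Then some admissible function equals $h$ on $(-\infty,x]$ and $h'$ on $[x',\infty)$. Indeed, by (3.1) the function $\tilde h$ so defined on the two half-lines satisfies all constraints. It extends to $\mathbb Z$ by the formula $\min_y[\tilde h(y)+\mathsf c(\cdot-y)]$.

### 3.3. Equilibrium measures

By (c), the admissible increment sequences form a mixing subshift of finite type. Give each letter $\eta_x$ the weight $e^{\lambda\eta_x}$. Let $e^{P(\lambda)}$ be the Perron eigenvalue of the resulting primitive transfer matrix, and $\pi$ the associated Markov measure. For an admissible word $\xi$ of length $k\ge R$ and sum $S(\xi)$,
$$\pi(\xi)=f_-(\xi)\,f_+(\xi)\,e^{\lambda S(\xi)-kP(\lambda)},\tag{3.2}$$
where $f_-,f_+>0$ depend only on the first and the last $R$ letters respectively. In particular, flips preserve $\pi$.

We use the following standard facts about finite Markov chains.

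- Expectations of local functions are analytic in $\lambda$. The mean increment is $\rho=P'(\lambda)$, and $\chi=P''(\lambda)$. By (a), all slopes in $[\rho_-,\rho_+]$ occur. Hence $\chi>0$, and $\lambda\mapsto\rho$ is a bijection onto $(\rho_-,\rho_+)$. This defines $\pi_\rho$.
- Ergodic averages of local functions have exponentially small large deviations. Moreover, $\pi(\exp[ck(S(\xi)/k-\rho)^2])\le C$ uniformly in $k$.
- The conditional laws on an interval, given two exterior configurations, can be coupled with at most $C_0$ disagreements on average, whatever the length of the interval. (Use a Doeblin coupling, changing one end at a time.)

The entropy $s(\rho)=P(\lambda)-\lambda\rho$ is smooth. By (3.2), at most $Ce^{ks(\rho)}$ words of length $k$ have sum $\rho k+O(1)$.

A *class* of a window is a set of configurations with prescribed letters outside the window and prescribed sum inside it. Classes are connected by (b), and every $\pi_\rho$ is uniform on them.

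**Lemma 3.1.** *(i) Let $f\in C^1[0,1]$ have slopes in $(\rho_-,\rho_+)$. Prescribe $h$ admissibly on each side of $(0,k)$, with $h(0)=kf(0)+o(k)$ and $h(k)=kf(1)+o(k)$. For every $\varepsilon>0$, at least $\exp(k\int_0^1s(f')-o(k))$ admissible completions stay within $\varepsilon k$ of $kf(\cdot/k)$.*

*(ii) Let $g$ be local. On a class of a window of length $k$ with sum $\rho k$, the mean of the spatial average of $g$ is $\pi_\rho(g)+o(1)$ as $k\to\infty$. This is uniform for $\rho$ in compact subsets of $(\rho_-,\rho_+)$.*

*Proof.* For (i), approximate $f$ by a piecewise linear function. Fill each piece with a word that is typical for its slope, leaving short macroscopic gaps, and close the gaps by (c). By (3.2), this gives the required number of completions.

For (ii), we may assume that the slopes converge to some $\rho$. By (i) and (3.2), the prescribed sum and boundary letters have $\pi_\rho$-probability $e^{-o(k)}$. A deviation of the average has exponentially small probability, so it remains unlikely after this conditioning. ∎

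## 4. Proof of Theorem 2.2

Fix an arc and a slope $\rho$, and write $\pi=\pi_\rho$.

### 4.1. Forms and flows

Admissible functions are the vertices of a graph with edges $(h,h+\delta_x)$. A *form* is an element $\omega$ of $L^2(\Omega^\uparrow,\pi)$, extended by zero outside $\Omega^\uparrow$. It assigns the value $\theta_x\omega$ to the edge $(h,h+\delta_x)$, and the opposite value to the reversed edge. Let $\mathcal E$ be the closure of the forms $df$ with $f$ local.

A *flow* is an antisymmetric function $J$ on edges, and $\operatorname{div}J(h)=\sum_{h'}J(h,h')$. It is *local* if the functions $J_x=J(h,h+\delta_x)$ are local functions of $\eta$ and vanish for all but finitely many $x$. In that case $\sum_z\theta_zJ$ is given by the form $\bar J=\sum_x\theta_{-x}J_x$. Since flips preserve $\pi$, for local $f$ we have
$$\sum_x\pi(J_x\nabla_xf)=-\pi(f\operatorname{div}J).\tag{4.1}$$

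A form is *closed* if it is orthogonal to $\bar Z$ for every local flow $Z$ with $\operatorname{div}Z=0$. By (4.1), the elements of $\mathcal E$ are closed. So is the constant form $1$: take for $f$ a sum of heights measured from a distant site.

The sum of a closed form along any loop of flips vanishes almost surely. To see this, take for $Z$ the flow that runs through the given loop from each configuration of an arbitrary cylinder set.

**Lemma 4.1.** *There exist a local flow $J$ and a local function $g$ such that*
$$\operatorname{div}J=g-\theta_1g,\qquad\langle1,\bar J\rangle=1,\qquad \pi_{\rho'}(g)=-\frac{\rho'-\rho}{\chi(\rho)}+O\big((\rho'-\rho)^2\big).$$

*Proof.* Choose integers $K,m$ with $\rho_-K+2K_0\le m<m+1\le\rho_+K-2K_0$. Let $k\in\{m,m+1\}$. Apply (c) to $h$ and $h(\cdot-K)+k$, at the points $z$ and $z+K$. It shows that a word of length $K$ and sum $k$ can be inserted between $\eta_z$ and $\eta_{z+1}$ in *any* admissible sequence.

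We choose this word, the *carrier*, as a function of the $R$ letters on each side of the cut. Call the resulting sequence $I_z^k\eta$; the letters to the right of the cut are shifted by $K$. The map $I_0^k$ is a bijection onto a cylinder event $E_k$. By (3.2), it multiplies probabilities by $e^{\lambda k-KP(\lambda)}$, for every $\lambda$.

The height functions of $I^k_0\eta$ and $I^k_1\eta$ agree outside a bounded interval. Join them by a path of flips of bounded length, chosen by a local rule. Sending a unit flow along each of these paths defines a local flow $J^k$ with divergence $\mathbf 1_{E_k}-\theta_1\mathbf 1_{E_k}$. Put
$$c_k=e^{KP(\lambda)-\lambda k},\qquad J=c_mJ^m-c_{m+1}J^{m+1},\qquad g=c_m\mathbf 1_{E_m}-c_{m+1}\mathbf 1_{E_{m+1}}.$$
The first claim is clear. The third follows from
$$\pi_{\rho'}(g)=e^{-K(P(\lambda')-P(\lambda))}e^{(\lambda'-\lambda)m}\big(1-e^{\lambda'-\lambda}\big).$$

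Let $\Phi_k(\eta)$ be the sum of a form $\omega$ along the path from $I_0^k\eta$ to $I_1^k\eta$. Then
$$\langle\omega,\bar J\rangle=\pi(\Phi_m)-\pi(\Phi_{m+1}).\tag{4.2}$$
For $\omega=1$, the quantity $\Phi_k$ is the change of area. It equals $K\eta_1-k+\theta_1f-f$, where $f$ is the area under the carrier, measured from its left end. Thus $\pi(\Phi_k)=K\rho-k$, and $\langle1,\bar J\rangle=1$. ∎

By (4.1), $\langle df,\bar J\rangle$ is a telescoping sum of covariances, and so it vanishes. Hence $\bar J\perp\mathcal E$, and the same holds under every $\pi_{\rho'}$. The next statement is the analog of Varadhan's theorem on closed forms. It is proved in Section 5.

**Proposition 4.2.** *If $\omega$ is closed and $\langle\omega,\bar J\rangle=0$, then $\omega\in\mathcal E$.*

Let $\omega_\rho$ be the projection of $1$ on $\mathcal E^\perp$. It is closed, and
$$\|\omega_\rho\|^2=\langle1,\omega_\rho\rangle=\mu(\rho),\qquad\langle\omega_\rho,\bar J\rangle=1.\tag{4.3}$$
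By Proposition 4.2, every closed form orthogonal to $\mathcal E$ is a multiple of $\omega_\rho$. By (4.3), such a form is orthogonal to $1-\mu(\rho)\bar J$. Consequently, for every $\varepsilon>0$ we can write
$$1-df=\mu(\rho)\bar J+\bar Z+\mathfrak r,\qquad \operatorname{div}Z=0,\qquad\|\mathfrak r\|\le\varepsilon,\tag{4.4}$$
with $f$, $Z$ and hence $\mathfrak r$ local.

### 4.2. Properties of $a$

*Positivity* follows from (4.3).

*Continuity.* Pair the local identity (4.4) with $\omega_{\rho'}$ under $\pi_{\rho'}$. This gives
$$|\mu(\rho')-\mu(\rho)\langle1,\bar J\rangle_{\rho'}|\le\|\mathfrak r\|_{\rho'}.$$
Let $\rho'\to\rho$ and then $\varepsilon\to0$.

*Boundedness.* The set $V$ contains a vector $(j,\rho_+j)$ with $j>0$. The variable $\rho_+j-h(0)+h(-j)$ is nonnegative, and it is at least $1$ on $\Omega^\uparrow$. Therefore
$$\mu(\rho)\le\pi_\rho(\Omega^\uparrow)\le j(\rho_+-\rho).$$
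On the other hand, $\rho_+-\rho$ is a positive algebraic function of $e^\lambda$ that vanishes at infinity. Its Puiseux series starts with $ce^{-q\lambda}$ for some $c,q>0$. Differentiating term by term gives $\chi=d\rho/d\lambda\sim q(\rho_+-\rho)$. Thus $D$ is bounded near $\rho_+$, and likewise near $\rho_-$.

### 4.3. The limit flow

**Lemma 4.3.** *Let $u$ be a bounded upper semicontinuous subsolution and $v$ a bounded lower semicontinuous supersolution on $\mathbb R^2\times[0,T)$. Suppose that $u\le v$ at time zero, and that $u\le c_0\le v$ outside a bounded set, for some constant $c_0$. Then $u\le v$.*

*Proof.* We use a penalization with flat directions, as in [GSS, OS]. Take a smooth symmetric convex body whose boundary has zero curvature wherever the normal is singular or opposite to a singular direction. Let $\psi$ be the fourth power of its gauge.

If the claim fails, then for small $\gamma$ and $\varepsilon$ the function
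$$u(z,t)-v(z',t)-\psi(z-z')/\varepsilon-\gamma/(T-t)$$
has a positive maximum at a positive time. Let $p$ and $Q$ be the gradient and Hessian of $\psi/\varepsilon$ there. The functions $F^+$ and $-F^-$ are upper semicontinuous. So the Crandall–Ishii lemma [CIL, Theorem 8.3] gives matrices $X\le Y$ with
$$\gamma/T^2\le F^+(p,X)-F^-(p,Y).$$
Its matrix inequality also gives $\mathbf t\cdot X\mathbf t\le0\le\mathbf t\cdot Y\mathbf t$ whenever $Q\mathbf t=0$.

If $-p/|p|$ is regular, the right side of the display is nonpositive because $X\le Y$. Otherwise $Q\mathbf t=0$ for all $\mathbf t\perp p$, and it is again nonpositive. This is a contradiction. ∎

This gives uniqueness. For existence, let $a_k$ be mollifications of $a$. They satisfy $0<a_k\le M$ and converge locally uniformly at regular directions. Let $u_k$ be the corresponding solutions of the standard theory [Gi].

Increasing functions of $|z-z_0|^2+2Mt$ are supersolutions for all $k$, and their negatives are subsolutions. These barriers show that the upper and lower half-relaxed limits of $u_k$ take the initial datum and equal $-1$ far away. The two limits are a subsolution and a supersolution. By Lemma 4.3 they coincide. Thus $u_k\to u$ uniformly on bounded time intervals, and Theorem 2.2 is proved. ∎

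## 5. Proof of Proposition 4.2

***Sketch of the strategy.*** *We construct a potential for $\omega$ on a window of size $n$ whose variance is $o(n^3)$. A reservoir of carriers next to the window removes the conservation law. A local change in the window is paid for by a round trip of one carrier, and the hypothesis $\langle\omega,\bar J\rangle=0$ says that this trip costs $o(n)$.*

Since $\omega$ is closed, its sum $\Phi(\eta,\eta')$ along a path of flips from $\eta$ to $\eta'$ does not depend on the path.

### 5.1. The reservoir

Fix an admissible word of length $2R$. Inserting in its middle the carrier of sum $m$, or of sum $m+1$, gives two words $\mathsf w_0$ and $\mathsf w_1$. Either can replace the other in any configuration.

Let $\Lambda=[-n,n]$, and place $\alpha n$ consecutive blocks of length $K+2R$ to its right. Here $\alpha$ is a large constant. A block is *free* if it holds $\mathsf w_0$ or $\mathsf w_1$. Let $\mathcal K$ be the $\sigma$-field generated by:

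- the set of free blocks;
- all letters that lie neither in $\Lambda$ nor in a free block;
- the total sum of the letters in $\Lambda$ and in the free blocks.

Consider an atom of $\mathcal K$ with $N$ free blocks. Its elements are pairs $(\xi,b)$, where $\xi$ is a word on $\Lambda$, $b\in\{0,1\}^N$, and $S(\xi)+|b|$ equals a constant $j$. The conditional law is uniform, so $\xi$ has the law
$$\nu(\xi)\propto\binom N{j-S(\xi)}=:e^{\lambda S(\xi)-U(S(\xi))}.$$

Put $p=e^\lambda/(1+e^\lambda)$. Call the atom *good* if $N\ge c\alpha n$ and $|(j-S(\xi))/N-p|\le C/\alpha$ for every admissible $\xi$. By the ergodic theorem, for suitable $c,C$ independent of $\alpha$, good atoms have total probability tending to one. On a good atom, the first differences of $U$ are $O(1/\alpha)$ and its second differences are $O(1/(\alpha n))$.

Let $B$ run over the nonempty intersections with $\Lambda$ of intervals of length $k_0$.

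**Lemma 5.1.** *For suitable $k_0$ and $\alpha$, and all large $n$, on every good atom and for every function $G$,*
$$\mathrm{Var}_\nu(G)\le\sum_B\nu\big(\mathrm{Var}_\nu(G\mid\xi_{\Lambda\setminus B})\big).$$

*Proof.* Consider the chain that resamples each $B$ at rate one. Couple two copies that are at Hamming distance $d$. Existing disagreements are erased at total rate $k_0d$. We now count the disagreements created.

At most $2Rd$ intervals $B$ have a disagreement among the $R$ letters on either side. For these, each conditional law is within $Ck_0/\alpha$ in total variation of the corresponding law under $\pi$. The update therefore creates at most $C_0+Ck_0^2/\alpha$ disagreements on average.

For the other intervals, the two laws differ only through the argument of $U$. They are within $Ck_0d/(\alpha n)$ of each other, and there are at most $3n$ such intervals.

Altogether, the drift of the distance is at most $(-k_0+2RC_0+Ck_0^2/\alpha)d$. This is at most $-d$ if first $k_0$ and then $\alpha$ are large. The semigroup then contracts Lipschitz constants at rate one, so the spectral gap is at least one [Ch]. ∎

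### 5.2. The variance of the potential

On each atom, let $F$ be the function of mean zero with $F(\eta')-F(\eta)=\Phi(\eta,\eta')$. Set
$$G=\mathbf 1_{\rm good}\,\pi(F\mid\mathcal K,\eta_\Lambda).$$

**Lemma 5.2.** *We have $\|G\|^2=o(n^3)$.*

*Proof.* By Lemma 5.1, it suffices to show that $G(\xi')-G(\xi)$ is $o(n)$ in $L^2$, uniformly over $B$ and over the boundedly many ways of changing $\xi$ into $\xi'$ inside $B$.

Let $h,h'$ be the two height functions, normalized to agree on the left. By symmetry, assume $S(\xi')\ge S(\xi)$. Interpolate through the functions $h'\wedge(h+i)$, $0\le i\le S(\xi')-S(\xi)$. Their increments agree outside $B$, and their weights are comparable. This reduces the claim to the cases $S(\xi')-S(\xi)\in\{0,1\}$. In the first case, the difference is an average of sums of boundedly many values of $\omega$, and is $O(1)$ in $L^2$.

In the second case, take $b$ uniform given $\xi$, and turn a uniformly chosen $1$ into a $0$. The result is uniform given $\xi'$. On good atoms $|b|\ge c\alpha n$. By Jensen's inequality, it is therefore enough to fix a block and show that $\Phi(\eta,\eta')$ is $o(n)$ in $L^2$, uniformly in the block. Here $\eta'$ is obtained by making the given change in $B$ and replacing $\mathsf w_1$ by $\mathsf w_0$ in that block, and we restrict to the event that this is possible.

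Delete the carrier from the block, and write $\eta=I_z^{m+1}\zeta$ and $\eta'=I_z^m\zeta'$. By (3.2), the laws of $\zeta$ and $\zeta'$ on our event are bounded by $C\pi$. Let $x$ be the right end of $B$, and follow the path
$$I_z^{m+1}\zeta\ \to\ I_x^{m+1}\zeta\ \to\ I_x^m\zeta'\ \to\ I_z^m\zeta'.$$
The two middle configurations have the same heights outside a bounded interval. Hence
$$\Phi(\eta,\eta')=\sum_{x\le y<z}\big[\Phi_m(\theta_y\zeta')-\Phi_{m+1}(\theta_y\zeta)\big]+O_{L^2}(1).$$
By (4.2) and the hypothesis, $\Phi_m$ and $\Phi_{m+1}$ have the same mean. The $L^2$ ergodic theorem concludes the proof. ∎

### 5.3. Conclusion

Let $\mathcal F_k=\sigma(\eta_x:|x|\le k)$ and $G_k=\pi(G\mid\mathcal F_k)$. Flips inside $\Lambda$ preserve $\pi$ and the atoms of $\mathcal K$. So for $k\le n$ and $|x|\le k-R$,
$$\nabla_xG_k=\pi(\mathbf 1_{\rm good}\,\theta_x\omega\mid\mathcal F_k).\tag{5.1}$$

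By orthogonality of martingale increments and Lemma 5.2, some $k\in[n/4,n/2]$ satisfies $\|G_{k+R+1}-G_k\|=o(n)$. For $k-R<|x|\le k+1$, applying (5.1) to $G_{k+R+1}$ then gives $\|\nabla_xG_k\|=o(n)$. For $|x|>k+1$ the gradient vanishes. Therefore
$$d\Big(\frac{G_k}{2k}\Big)=\frac1{2k}\sum_{|x|\le k-R}\theta_{-x}\,\pi(\mathbf 1_{\rm good}\,\theta_x\omega\mid\mathcal F_k)+o_{L^2}(1).$$
By uniform integrability and martingale convergence, the right side tends to $\omega$. ∎

## 6. Scaling limit of the droplet: proof of Theorem 2.3

### 6.1. Monotonicity

By (H1), the cost of adding a site to $A$ is nonincreasing in $A$. We run all processes with the same clocks and coins. Suppose that two of them are ordered in a region at some time, and remain ordered at the exterior sites within interaction range before time $t$. Then they are ordered in the region up to and including time $t$. In particular, the height dynamics preserves inequalities of the form $h\le h'+j$.

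If $n$ is singular, the set $V$ of an adjacent arc satisfies $n\cdot v\ge0$ for all $v\in V$, with equality for some $v$. So the half-planes $\{n\cdot z\le c\}$ are $V$-ideals from which no flip is possible. It follows that $\mathcal A_L(t)$ stays in a fixed bounded polygon. It also follows that a spin cannot flip if it agrees with all the spins within range.

### 6.2. Proof of Theorem 2.3

We need two ingredients. The first concerns small perturbations of a regular slope.

**Proposition 6.1.** *Fix an arc, $\rho\in(\rho_-,\rho_+)$, and $w_0\in C^2[-1,1]$ with $w_0(\pm1)=0$, extended by zero. Let $w$ solve $w_t=D(\rho)w_{xx}$ with initial datum $w_0$ and zero boundary values. Run the height dynamics on the sites $|x|<\ell$, starting from $h_0(x)=\lfloor\rho x+\delta\ell w_0(x/\ell)\rfloor$. For all $T,\varepsilon>0$ and all sufficiently small $\delta>0$, w.h.p. as $\ell\to\infty$,*
$$|h_{\ell^2t}(x)-\rho x-\delta\ell\, w(x/\ell,t)|\le\varepsilon\delta\ell\qquad\text{for all }|x|\le\ell,\ t\le T.$$

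The second says that the middle of a facet in a singular direction has zero speed.

**Proposition 6.2.** *Let $n$ be singular. Use coordinates $(x,y)$ in a basis of $\mathbb Z^2$ such that $y$ is a positive multiple of $n\cdot z$. There is a constant $C$ with the following property. Let $0<r\le1$, $0<b\le1/8$ and $\beta>0$ satisfy*
$$C\Big(b+\sqrt{\beta^{-1}b\log(1/b)}\Big)\le r.\tag{6.1}$$
*Then w.h.p. the following holds for every $t\le b/\beta$. If the droplet contains $[-r,r]\times[-b,0]$ at time zero, and contains $[-r,r]\times[-2b,-b]$ during $[0,t)$, then it contains $[-r/2,r/2]\times[-b,-\beta t]$ at time $t$.*

The origins of space and time are arbitrary. Since the complement of a $V$-ideal is a $(-V)$-ideal, the same statement holds for the "$+$" spins.

We use Proposition 6.1 in the following form. Take coordinates in the basis $(e_1,e_2)$, and fix $\rho,\kappa,y_0,T,\varepsilon$. Put
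$$q(x)=y_0r^2+\rho x+\kappa x^2/2,\qquad \mathbf Q=\{|x|<r,\ |y|<Cr\},$$
with $C$ large. Let $\hat w$ solve $\hat w_t=D(\rho)\hat w_{xx}$ on $[-1,1]$, with $\hat w=\kappa x^2/2$ on the parabolic boundary.

**Lemma 6.3.** *For small $r$ and any $t_1\ge0$, w.h.p. the following holds for every $t\in[t_1,t_1+Tr^2]$. Suppose that the droplet lies below $q$ in $\mathbf Q$ at time $t_1$, and at the exterior sites within range of $\mathbf Q$ during $[t_1,t)$. Then at time $t$ it lies, in $\mathbf Q$, below*
$$y_0r^2+\rho x+r^2\hat w\big(x/r,(t-t_1)/r^2\big)+\varepsilon r^2.$$

*Proof.* On each coset of $\Gamma$, run the process of Proposition 6.1 with $\ell=rL$, $\delta=r$ and $w_0=\kappa(x^2-1)/2$. Translate it vertically so that it starts $O(1)$ lattice units above $q$. Its ends are fixed and its slopes are bounded, so it stays in $\mathbf Q$. By Lemma 2.1, the union of these subgraphs follows the spin dynamics in $\mathbf Q$ with frozen exterior. Now apply monotonicity. ∎

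*Proof of Theorem 2.3 given Propositions 6.1 and 6.2.* Let $\mathcal A^*$ be the set of points $(z,t)$ such that, for every space-time neighborhood, the probability that $\mathcal A_L$ meets the neighborhood does not tend to zero. This set is deterministic and closed. Any compact set disjoint from it is avoided w.h.p. We show that it is a subsolution.

**Step 1: finite speed.** We claim that for each $\varrho>0$ there is $t(\varrho)>0$ with the following property. If a ball of radius $2\varrho$ has no "$-$" spin at a given time, then w.h.p. the concentric closed ball $\mathbf B$ of radius $\varrho$ has none for a further time $t(\varrho)$.

Take $z\in\partial\mathbf B$, and center coordinates there. Suppose first that the inner normal of $\mathbf B$ at $z$ is regular. Locally, the complement of $\mathbf B$ lies below some parabola $\rho x+\kappa_0x^2/2$. Apply Lemma 6.3 with $y_0=-1$, $\kappa=\kappa_0+4$, and small $T,\varepsilon,r$.

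If the inner normal is singular, apply Proposition 6.2 to the "$+$" spins. Place the top of the rectangle at height $b/2$ beyond $z$, and take $r=c\sqrt b$, so that the lower rectangle lies in $\mathbf B$. Condition (6.1) holds if $b$ is small and $\beta$ is large.

In both cases we obtain the same conclusion. W.h.p., during a fixed positive time, no "$-$" spin is present in a fixed neighborhood of $z$ unless one has appeared in $\mathbf B$ strictly earlier. Finitely many such neighborhoods cover $\partial\mathbf B$. The first "$-$" spin in $\mathbf B$ would have to appear within $O(1/L)$ of $\partial \mathbf B$, so the claim follows.

In particular, the slice of $\mathcal A^*$ at time zero lies in $\mathcal D$.

In Steps 2–4, let $(z_0,t_0)\in\mathcal A^*$ with $t_0>0$. Let $\varphi$ be smooth with $\varphi(z_0,t_0)=0$, and suppose that $\varphi\ge0$ on $\mathcal A^*\cap\{t\le t_0\}$ near this point. We prove that
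$$\partial_t\varphi\le F^+(\nabla\varphi,\nabla^2\varphi)\quad\text{at }(z_0,t_0).\tag{6.2}$$
We translate the point to $(0,0)$. When $\nabla\varphi\ne0$, put $n=-\nabla\varphi/|\nabla\varphi|$.

**Step 2: $n$ is regular.** In the basis $(e_1,e_2)$, the set $\{\varphi\ge0\}$ is locally a subgraph $\{y\le\psi(x,t)\}$, where
$$\psi=\rho x+\sigma t+\kappa_0x^2/2+o(x^2+|t|).$$
Inequality (6.2) reads $\sigma\le D(\rho)\kappa_0$. Suppose that it fails. Take $y_0=T^2-\sigma T$ and $\kappa=\kappa_0+2|\sigma|T$. For $|x|\le2r$ and $-Tr^2\le t\le0$,
$$q(x)-\psi(x,t)=T^2r^2-\sigma(t+Tr^2)+|\sigma|Tx^2+o(r^2).$$
For small $r$, this is positive whenever $t=-Tr^2$ or $|x|\ge r$. So the hypotheses of Lemma 6.3 hold w.h.p. from $t_1=-Tr^2$ until time zero. Since $\mathcal A^*$ is closed, they hold until a slightly later time.

At $(0,0)$, the bound of the lemma is
$$r^2\big(T^2-\sigma T+\hat w(0,T)+\varepsilon\big)=r^2\big((D(\rho)\kappa_0-\sigma)T+o(T)+\varepsilon\big).$$
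This is negative for small $T$ and $\varepsilon$. Thus a neighborhood of $(0,0)$ is avoided w.h.p., contradicting $(0,0)\in\mathcal A^*$.

**Step 3: $n$ is singular.** Use orthonormal coordinates with $n=(0,1)$. On a small cylinder $\{|x|\le r,\ -r^2\le t\le0\}$, define the upper semicontinuous function
$$\Psi(x,t)=\sup\{y\in[-r,r]:(x,y,t)\in\mathcal A^*\}.$$
If (6.2) fails, there are $\kappa>0$ and $\sigma>M\kappa$ such that
$$\Psi(0,0)=0,\qquad \Psi\le\sigma t+\kappa x^2/2-c(x^2+|t|).$$

We insert a facet into this parabola. For $d\ge0$, let
$$m(d)=\max\Big[\Psi(x,t)-\sigma t-\frac\kappa2(|x|-d)_+^2\Big].$$
The function $m$ is nondecreasing, and $m(0)=0$. For $d\le d_0$ with $d_0$ small, all maximizers are close to the origin.

At a maximizer with $|x|>d$, the set $\mathcal A^*$ is touched by a smooth graph of small nonzero slope. That direction is regular, so Step 2 gives $\sigma\le M\kappa$, which is false. Hence all maximizers satisfy $|x|\le d$. It follows that
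$$0\le m(d)-m(d')\le\kappa(d-d')^2/2\qquad\text{for }0\le d'<d\le d_0.$$
So $m(d_0)=0$, and therefore $\Psi\le\sigma t$ for $|x|\le d_0$.

Now apply Proposition 6.2 to the "$+$" spins, which lie above this facet. Start at time $-T$ from the level $y=-3\sigma T/4$. In the present units, take depth $b=\sigma T$, speed $\beta=\sigma/2$, and a fixed small width.

The supporting rectangle lies in $\{y\ge\sigma T/4\}$, so it is disjoint from $\mathcal A^*$ until slightly after time zero. Condition (6.1) holds for small $T$. At time zero, the protected level is $y=-\sigma T/4$. Again a neighborhood of $(0,0)$ is avoided w.h.p., a contradiction.

**Step 4: $\nabla\varphi=0$.** Let $M'>M$. Consider a closed ball that is initially disjoint from $\mathcal A^*$ and whose squared radius decreases at rate $2M'$. It stays disjoint from $\mathcal A^*$ as long as its radius is positive. Indeed, at a first time of contact, Step 1 excludes contact in the interior, and Steps 2 and 3 exclude contact on the boundary.

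If (6.2) fails, Taylor's formula gives $M''>M$ such that, for small $|t|$ with $t<0$, the closed ball of squared radius $2M''|t|$ is disjoint from the slice of $\mathcal A^*$ at time $t$. Taking $M<M'<M''$, we find $(0,0)\notin\mathcal A^*$. This completes the proof of (6.2).

**Step 5: comparison.** Consider the function equal to $0$ on $\mathcal A^*$ and to $-1$ elsewhere. By (6.2) it is a subsolution, and by Step 1 it is at most $u$ at time zero. Lemma 4.3 gives $\mathcal A^*\subset\{u\ge0\}$. Since the droplet stays bounded, this is the second inclusion of the theorem.

Proposition 6.1 is two-sided, so the same argument applies to the "$+$" spins. It shows that their envelope lies in $\{u\le0\}$, which gives the first inclusion. ∎

### 6.3. Proof of the corollaries

*Proof of Corollary 2.4.* We use the following classical result for a smooth positive anisotropy. A smooth Jordan curve has a smooth embedded evolution that shrinks to a point, provided that the anisotropy is even [Oa, CZ2] or the curve has positive curvature [CZ1]. The enclosed area decreases at a constant rate, equal to the integral of the anisotropy.

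If $W(X)=W(\mathsf B\setminus X)$, the construction of Section 3.1 assigns opposite sets $V$ to opposite arcs. Choosing opposite bases for them, we see that $a$ is even.

By monotonicity and approximation from inside and outside, we may assume that $\partial\mathcal D$ is smooth, with positive curvature in the convex case. Let $u_k$ be as in Section 4.3. Its level sets near level zero are the classical solutions [Gi]. Hence, for small $|s|$,
$$|\{u_k(\cdot,t)>s\}|=\big(|\{u(\cdot,0)>s\}|-\bar at\big)_+.$$
The right side is continuous in $s$, so uniform convergence gives the same identity for $u$. An open set of zero area is empty. Both claims now follow from Theorem 2.3. ∎

*Proof of Corollary 2.5.* Pairing the neighbors $z+v$ and $z-v$ shows that Lemma 2.1 holds with $V=\{v\in\mathcal N:n\cdot v>0\}$. Two consecutive vertices $v,v'$ of $\mathcal P$ span, together with $0$, a triangle that contains no other lattice point. So they form a basis of $\mathbb Z^2$.

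For tangent directions between them, the semigroup $\mathbb S$ is generated by $v$ and $-v'$, up to exchanging the two vectors. Take $e_1=v$ and $e_2=v-v'$. The increments are then arbitrary elements of $\{-1,0\}$, and $\pi_\rho$ is a product measure.

On $\Omega^\uparrow$ we have $\eta_1-\eta_0=1$. Hence $\langle1,df\rangle=\sum_x\pi((\eta_0-\eta_1)\theta_xf)=0$. Thus $\mu=\pi(\Omega^\uparrow)=\chi$ and $D=1/2$. The vector $e_1+\rho e_2$ runs through the side $[v,v']$ of $\mathcal P$. This gives the formula for $a$, and $\bar a=|\mathcal P|=N/2$. ∎

### 6.4. A martingale estimate

Both remaining proofs use the forward–backward decomposition of Lyons and Zheng [LZ].

**Lemma 6.4.** *Let $(h_t)$ cross each edge of a finite graph at rate $1/2$, starting from the uniform law. Let $J$ be a flow with $|J|\le J_0$ and $\sum_{h'}J(h,h')^2\le Q$ for all $h$ in a set $\mathcal G$. Let $N_t$ be the sum of $J$ over the jumps up to time $t$, and $I_t=\int_0^t\operatorname{div}J(h_s)\,ds$. Then, for $0<\gamma\le QT/J_0$,*
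$$\mathbb P\Big(h_t\in\mathcal G\ \forall t\le T,\ \ \sup_{t\le T}(|N_t|+|I_t|)\ge\gamma\Big)\le4e^{-c\gamma^2/(QT)}.$$

*Proof.* The process $N_t-I_t/2$ is a martingale. By reversibility, $-N_t-I_t/2$ is an increment of the same martingale for the reversed path. Apply Freedman's inequality to both. ∎

### 6.5. Proof of Proposition 6.1

Let $\nu_\ell$ be the uniform law on the state space, and put
$$w^\ell(x,t)=\frac{h_{\ell^2t}(\ell x)-\rho\ell x}{\delta\ell}.$$
We choose parameters in the following order: small numbers $\varepsilon_1$ and $\varepsilon_2$; a decomposition (4.4) with $\|\mathfrak r\|\le\varepsilon_2$; a small $\delta$; a large integer $k$. Finally $\ell\to\infty$.

**Step 1: comparison with equilibrium.** Start instead from $\nu_\ell$ conditioned on $\|h-h_0\|_\infty\le\varepsilon_1\delta\ell$. By monotonicity, this changes $w^\ell$ by at most $\varepsilon_1$. By Lemma 3.1(i), the conditioning event has probability at least
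$$\exp\Big(\ell\int_{-1}^1[s(\rho+\delta w_0')-s(\rho)]\,dx-o(\ell)\Big)\ge e^{-C_1\delta^2\ell}.$$
We used $\int w_0'=0$. The constant $C_1>0$ depends only on $\rho$ and $w_0$. So the law of our process is at most $e^{C_1\delta^2\ell}$ times the stationary law.

Let $\bar\eta_x$ be the average increment over $(x,x+k]$. Let $\mathcal G$ be the set of states such that
$$\sum_{|x|\le\ell}(\bar\eta_x-\rho)^2\le C_2\delta^2\ell,\tag{6.3}$$
and such that the sum of the squares of $\mathfrak r$ over the incident edges is at most $5\varepsilon_2^2\ell$.

By Lemma 3.1(i), $\nu_\ell\le e^{o(\ell)}\pi$ on the relevant window. Hölder's inequality over the $k$ shifts, together with (3.2), gives
$$\pi\Big(\exp\Big[c\sum_x(\bar\eta_x-\rho)^2\Big]\Big)\le C^{\ell/k+1}.$$
The second condition fails with probability at most $e^{-c(\mathfrak r)\ell}$. Hence $\nu_\ell(\mathcal G^c)\le e^{-2C_1\delta^2\ell}$, for a suitable $C_2$ depending only on $\rho$ and $w_0$.

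The stationary chain enters $\mathcal G^c$ at rate at most $C\ell\,\nu_\ell(\mathcal G^c)$. So w.h.p. our process stays in $\mathcal G$ up to time $T\ell^2$.

**Step 2: the drift of a Fourier mode.** Let $G(x)=\sin(j\pi(x+1)/2)$ for a fixed $j\geq 1$, and set
$$Y=\sum_{|x|<\ell}G(x/\ell)\big(h(x)-\rho x-\theta_xf\big).$$
On an edge at $x$, the gradient of $Y$ is $G(x/\ell)\theta_x(1-df)+O(1/\ell)$. By (4.4),
$$\nabla Y=\sum_zG(z/\ell)\,\theta_z(\mu J+Z)+\mathcal R,\qquad \mathcal R_x=G(x/\ell)\,\theta_x\mathfrak r+O(1/\ell).\tag{6.4}$$
Here we omit the $O(1)$ values of $z$ closest to $\pm\ell$, where $G=O(1/\ell)$.

The generator is $\mathscr L=\frac12\operatorname{div}\nabla$. Using Lemma 4.1 and summing by parts,
$$2\mathscr LY=\frac\mu\ell\sum_zG'(z/\ell)\,\theta_zg+\operatorname{div}\mathcal R+O(1/\ell).$$

Write $g=-(\eta_0-\rho)/\chi+\tilde g$, so that $\pi_{\rho'}(\tilde g)=O((\rho'-\rho)^2)$. At a cost $O(k/\ell)$, replace $\tilde g$ by its spatial average over a window of length $k$. Split this average into its mean on the class of the window and a remainder.

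The remainder has mean zero on every class, and classes are connected. It is therefore the divergence of a local flow. Because of the prefactor $1/\ell$, we can absorb it into $\mathcal R$ while keeping the estimate on $\mathcal R_x$ in (6.4).

By Lemma 3.1(ii) and the boundedness of $\tilde g$, the class mean is at most $C(\bar\eta_z-\rho)^2+o_k(1)$ in absolute value. By (6.3), its total contribution is $O(\delta^2)$ on $\mathcal G$ when $k$ is large.

A second summation by parts now gives, on $\mathcal G$,
$$\mathscr LY=\frac{D(\rho)}{\ell^2}\sum_xG''(x/\ell)(h(x)-\rho x)+\frac12\operatorname{div}\mathcal R+O(\delta^2).\tag{6.5}$$

**Step 3: conclusion.** Apply Lemma 6.4 to $\mathcal R$, with $Q=C\varepsilon_2^2\ell$, time horizon $T\ell^2$ and $\gamma=\varepsilon_1\delta\ell^2$. The resulting bound is
$$4\exp\big(-c\,\varepsilon_1^2\delta^2\ell/(T\varepsilon_2^2)\big).$$
For small $\varepsilon_2$, this beats the factor $e^{C_1\delta^2\ell}$. So w.h.p. the time integral of $\operatorname{div}\mathcal R$ never exceeds $\varepsilon_1\delta\ell^2$ in absolute value. The martingale part of $Y$ has variance $O(\ell^3)$, and is negligible on the scale $\delta\ell^2$.

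Integrate (6.5) and divide by $\delta\ell^2$. W.h.p., for all $t\le T$,
$$\Big|\int Gw^\ell(\cdot,t)-\int Gw_0-D(\rho)\int_0^t\!\!\int G''w^\ell\Big|\le C\varepsilon_1.$$
Solving this linear relation shows that any fixed number $j_0$ of sine coefficients of $w^\ell-w$ are bounded by $C\varepsilon_1$, uniformly in $t\le T$.

By (6.3), $w^\ell(\cdot,t)$ is uniformly within $o(1)$ of a function whose $H^1_0$ norm is bounded in terms of $C_2$. The $H^1_0$ norm of $w(\cdot,t)$ is bounded too. So the remaining modes contribute at most $Cj_0^{-1/2}$ in the uniform norm. Choose $j_0$ large and then $\varepsilon_1$ small. ∎

### 6.6. Proof of Proposition 6.2

***Sketch of the strategy.*** *We give up rows from the top at speed $\beta$. A row stays at depth of order $2^k$ below the current top for a time of order $2^kL/\beta$. During that time, a reversible barrier shows that its ends recede by about $\sqrt{2^kL\log(L/2^k)/\beta}$ at most. These losses are summable over $k$.*

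We use lattice units and unscaled time. Enlarge $R$ so that it bounds the interaction range in the present coordinates.

For one of the two arcs adjacent to $n$, the set $V$ lies in $\{y>0\}\cup\{y=0,\ x>0\}$. It contains a vector $(q,0)$ with $q>0$, and a vector $v=(v_1,v_2)$ with $v_2\ge1$. We use this arc on the half-plane $x\ge0$. The other arc is used in the same way on $x\le0$.

Let $k_*$ be the least integer with $2^{k_*}-1\ge bL$. Set $x_{k_*}=rL$ and, for $0\le k<k_*$,
$$d_k=C_3\sqrt{\beta^{-1}2^kL\log(L/2^k)},\qquad x_k=x_{k+1}-3R2^k-d_k.$$
The constant $C_3$ is fixed below. Summing over $k$, condition (6.1) gives $x_0\ge rL/2$.

Call $[iL/\beta,(i+1)L/\beta]$ *epoch $i$*, for $0\le i\le bL$. During epoch $i$, consider the statements
$$(\mathrm E_k):\qquad A\ \supset\ \{|x|\le x_k,\ -bL<y\le-i-2^k+1\}.$$
Statement $(\mathrm E_{k_*})$ is vacuous, and $(\mathrm E_0)$ gives the proposition.

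**The barriers.** For $k<k_*$ and each $i$, let $j=\max(-bL,-i-2^{k+1}+1)$, and define
$$\Pi=\{y\le j\}\cup\{j<y\le-i,\ x\le x_{k+1}-R(y-j)\},\qquad \Pi'=\Pi\cap\{y>j,\ x\ge0\}.$$
The set $\Pi$ is a $V$-ideal. Barrier $(k,i)$ starts from $\Pi$ at the beginning of epoch $\max(0,i-2^{k+1}+1)$. It runs until the end of epoch $i$, with all sites outside $\Pi'$ frozen. By Lemma 2.1, it is a symmetric chain on the $V$-ideals that agree with $\Pi$ outside $\Pi'$.

Each row has at most $2q$ flippable sites, so at most $C2^k$ flips are possible from any state. On each coset of $\mathbb Z(q,0)+\mathbb Zv$, a state is determined by a monotone path in a box of size $CL\times C2^k$. Hence the number of states is at most $\exp(C2^k\log(L/2^k))$.

Say that the barrier *fails* if at some time it misses a site $z=(x,y)$ with $0\le x\le x_k$ and $j<y\le-i-2^k+1$. Being an ideal, it then also misses all the sites
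$$z+lv+l'(q,0),\qquad0\le l\le(2^k-1)/v_2,\quad0\le l'\le d_k/q.$$
These sites lie in $\Pi$, by the definition of $x_k$. So the area has dropped by at least $c2^kd_k$.

Apply Lemma 6.4 to the gradient of the area, with $Q=C2^k$ and $T=2^{k+1}L/\beta$. Starting from a fixed state costs a factor equal to the number of states. The probability of failure is therefore at most
$$4\exp\big(C2^k\log(L/2^k)-c\beta d_k^2/L\big)\le L^{-3},$$
if $C_3$ is large. Here we used $2^k\log(L/2^k)\ge\log L$. There are $O(L\log L)$ barriers, so w.h.p. none of them fails, on either side.

**The comparison.** Suppose that no barrier fails and that the hypotheses of the proposition hold before time $t$. All the statements $(\mathrm E_k)$ are true initially, and they only become weaker from one epoch to the next.

Suppose that they are first violated at a time $t_*\le t$, in epoch $i$. Let $k$ be the largest index violated at that time. By symmetry, assume that the missing site has $x\ge0$. Since $(\mathrm E_{k+1})$ holds, this site lies in the set $\Pi'$ of barrier $(k,i)$. We check that $A$ dominates this barrier.

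- When the barrier starts, $A\supset\Pi'$. This follows from $(\mathrm E_{k+1})$ in epoch $i-2^{k+1}+1$, or from the initial condition.
- Before $t_*$, the set $A$ contains the sites with $y\le j$ that are within range of $\Pi'$. This follows from $(\mathrm E_{k+1})$ and the hypothesis on the lower rectangle.
- Before $t_*$, the set $A$ contains the sites with $-R\le x<0$ and $j<y\le-i$. This follows from $(\mathrm E_0)$.

The last two items cover all the frozen sites of $\Pi$ within range of $\Pi'$. By monotonicity, $A$ contains the barrier inside $\Pi'$ up to and including time $t_*$. Since the barrier has not failed, it contains the missing site. This is a contradiction. ∎

## References

[BaS] K. Bannai, M. Sasada, *Varadhan's decomposition of shift-invariant closed $L^2$-forms for large scale interacting systems on the Euclidean lattice*, arXiv:2111.08934.

[BS] G. Barles, P. E. Souganidis, *A new approach to front propagation problems: theory and applications*, Arch. Rational Mech. Anal. 141 (1998).

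[BT] L. Bertini, C. Toninelli, *Exclusion processes with degenerate rates: convergence to equilibrium and tagged particle*, J. Stat. Phys. 117 (2004).

[CMST] P. Caputo, F. Martinelli, F. Simenhaus, F. L. Toninelli, *"Zero" temperature stochastic 3D Ising model and dimer covering fluctuations: a first step towards interface mean curvature motion*, Comm. Pure Appl. Math. 64 (2011).

[CSS] L. Chayes, R. H. Schonmann, G. Swindle, *Lifshitz' law for the volume of a two-dimensional droplet at zero temperature*, J. Stat. Phys. 79 (1995).

[Ch] M.-F. Chen, *Trilogy of couplings and general formulas for lower bound of spectral gap*, in Probability Towards 2000, Springer, 1998.

[CZ1] K.-S. Chou, X.-P. Zhu, *Anisotropic flows for convex plane curves*, Duke Math. J. 97 (1999).

[CZ2] K.-S. Chou, X.-P. Zhu, *The Curve Shortening Problem*, Chapman & Hall/CRC, 2001.

[CIL] M. G. Crandall, H. Ishii, P.-L. Lions, *User's guide to viscosity solutions of second order partial differential equations*, Bull. Amer. Math. Soc. 27 (1992).

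[DOPT] A. De Masi, E. Orlandi, E. Presutti, L. Triolo, *Glauber evolution with Kac potentials I*, Nonlinearity 7 (1994).

[Ed] J. Edmonds, *Submodular functions, matroids, and certain polyhedra*, in Combinatorial Structures and Their Applications, Gordon and Breach, 1970.

[Fu] T. Funaki, *Interface motion from Glauber–Kawasaki dynamics of non-gradient type*, 2026.

[FS] T. Funaki, H. Spohn, *Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model*, Comm. Math. Phys. 185 (1997).

[GG] S. Ganguly, R. Gheissari, *Polynomial mixing for 2D Ising with plus boundary conditions*, arXiv:2611.31180.

[Gi] Y. Giga, *Surface Evolution Equations: A Level Set Approach*, Birkhäuser, 2006.

[GSS] M. E. Gurtin, H. M. Soner, P. E. Souganidis, *Anisotropic motion of an interface relaxed by the formation of infinitesimal wrinkles*, J. Differential Equations 119 (1995).

[KS] M. A. Katsoulakis, P. E. Souganidis, *Generalized motion by mean curvature as a macroscopic limit of stochastic Ising models with long range interactions and Glauber dynamics*, Comm. Math. Phys. 169 (1995).

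[KLO] C. Kipnis, C. Landim, S. Olla, *Hydrodynamical limit for a nongradient system: the generalized symmetric exclusion process*, Comm. Pure Appl. Math. 47 (1994).

[KO] P. L. Krapivsky, J. Olejarz, *Limiting shapes in two-dimensional Ising ferromagnets*, arXiv:1303.5128.

[La] H. Lacoin, *Approximate Lifshitz law for the zero-temperature stochastic Ising model in any dimension*, Comm. Math. Phys. 318 (2013).

[LST1] H. Lacoin, F. Simenhaus, F. L. Toninelli, *Zero-temperature 2D stochastic Ising model and anisotropic curve-shortening flow*, J. Eur. Math. Soc. 16 (2014).

[LST2] H. Lacoin, F. Simenhaus, F. L. Toninelli, *The heat equation shrinks Ising droplets to points*, Comm. Pure Appl. Math. 68 (2015).

[Li] I. M. Lifshitz, *Kinetics of ordering during second-order phase transitions*, Sov. Phys. JETP 15 (1962).

[LZ] T. J. Lyons, W. Zheng, *A crossing estimate for the canonical process on a Dirichlet space and a tightness result*, Astérisque 157–158 (1988).

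[Oa] J. A. Oaks, *Singularities and self-intersections of curves evolving on surfaces*, Indiana Univ. Math. J. 43 (1994).

[OS] M. Ohnuma, M.-H. Sato, *Singular degenerate parabolic equations with applications to geometric evolutions*, Differential Integral Equations 6 (1993).

[Sp] H. Spohn, *Interface motion in models with stochastic dynamics*, J. Stat. Phys. 71 (1993).

[Va] S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions II*, Pitman Res. Notes Math. 283 (1993).

[VY] S. R. S. Varadhan, H.-T. Yau, *Diffusive limit of lattice gas with mixing conditions*, Asian J. Math. 1 (1997).
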